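\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\tr}{\mathsf t}
\newcommand{\p}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\pmat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title[MacMahon Series and Central $L$-values]{MacMahon Series and the Nonvanishing of Central $L$-values in Every Weight}
\author{Claude}
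\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cubic relations among MacMahon-type $q$-series are governed by the vanishing of central values of modular $L$-functions. We decide this vanishing for infinitely many levels and all weights. If $M\in\{1,3,5,7,9,15\}$ and $n\ge0$, then a newform of level $2^nM$ and trivial character has nonzero central value if and only if its root number is $+1$. The case of level one is a recent theorem of Jin. We prove the same statement for infinitely many further $M$ when the Hecke eigenvalues are even. As an application, we show that the normalized series $\U_t(a;q)$ attached to all roots of unity of $2$-power order satisfy no homogeneous cubic relation.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}
MacMahon's generalized divisor sums \cite{Mac} are the coefficients, at $a=-2$, of the series
\[
\U_t(a;q):=\sum_{1\le n_1<\cdots<n_t}\ \prod_{j=1}^t\frac{q^{n_j}}{1+aq^{n_j}+q^{2n_j}},\qquad \U_0(a;q):=1.
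\]
Andrews and Rose \cite{AR} showed that $\U_t(-2;q)$ is quasimodular of weight at most $2t$. The parameter $a$ is due to Amdeberhan, Andrews, and Tauraso \cite{AAT}. Nazaroglu, Pandey, and Singh \cite{NPS} found that the values $a=2,1,0,-1$ lead to the levels $2,3,4,6$. They also proved that $q^{-t(t+1)/2}\U_t(a;q)$ tends to $1/J(a;q)$, where
\[
J(a;q):=\prod_{n\ge1}(1-q^n)(1+aq^n+q^{2n}).
\]
This suggests the normalization $\V_t(a;q):=J(a;q)\,\U_t(a;q)$, and one may ask which relations these series satisfy. A product of three of them is a theta series for $x^2+y^2+z^2$, and such a theta series can vanish because a central $L$-value does. The weights and the powers of $2$ in the levels that occur are unbounded. So we are led to the problem of proving nonvanishing for \emph{every} newform in such a family.

Throughout, $f=\sum\lambda_f(n)q^n$ is a newform of weight $2k\ge2$ on $\Gamma_0(N)$. The center of its functional equation is $s=k$, and $L(f,k)=0$ if the root number $\varepsilon(f)$ is $-1$. When $\varepsilon(f)=+1$, analytic methods give nonvanishing for a positive proportion of forms \cite{IS}. For $N=1$, Xue \cite{Xue} obtained proportion one, also for each fixed quadratic twist, and Jin \cite{Jin} proved Zagier's conjecture that there are no exceptions. Both authors also obtain complete nonvanishing for certain quadratic twists of level one forms. Our main result allows an arbitrary power of $2$ in the level.

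\begin{theorem}\label{thm:main}
Let $n\ge0$ and $M\in\{1,3,5,7,9,15\}$. For every newform $f$ of weight $2k\ge2$ on $\Gamma_0(2^nM)$, we have
\[
L(f,k)\neq0\quad\Longleftrightarrow\quad\varepsilon(f)=+1.
\]
\end{theorem}

In particular, this covers all levels $N\le10$. It follows from a result for infinitely many $M$. We call $f$ \emph{$2$-Eisenstein} if there is a prime $\p$ of $\overline\Q$ above $2$ such that $\lambda_f(\ell)\equiv0\pmod\p$ for all primes $\ell\nmid2N$.

\begin{theorem}\label{thm:general}
Suppose that $M$ is of one of the following types, where $p$ and $p'$ are primes:
\begin{enumerate}
\item[(A)] $M=p^m$ with $m\ge0$ and $p\equiv\pm3\pmod8$;
\item[(B)] $M=p$ with $p\equiv7\pmod{16}$;
\item[(C)] $M=pp'$ with $p\equiv3$ and $p'\equiv5\pmod 8$.
\end{enumerate}
If $f$ is a $2$-Eisenstein newform of weight $2k\ge2$ on $\Gamma_0(2^nM)$ with $\varepsilon(f)=+1$, then $L(f,k)\ne0$.
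\end{theorem}

\begin{remarks}\hfill\break
(1) Some condition on $M$ is necessary. The elliptic curves $y^2=x^3+14x$ and $y^2=x^3-17x$ have analytic rank two. They give $2$-Eisenstein newforms with $M=7^2$ and $M=17^2$.\\
(2) When $\varepsilon(f)=-1$, we prove nothing about the order of the central zero.\\
(3) We follow Jin \cite{Jin} in restricting a form of half-integral weight to residue classes before reducing it modulo $2$. Passing to integral weight by multiplying with a theta function is a device of Ono and Skinner \cite{OS}. The Hecke algebra modulo $2$ was determined in level one by Nicolas and Serre \cite{NS}. It was studied through pseudo-representations by Bella\"iche \cite{Be} and, in levels $3$ and $5$, by Deo and Medvedovsky \cite{DM}. The new ingredient here is Theorem~\ref{thm:traces}. It shows that the relations of tame ramification force the relevant products of Hecke operators to vanish, whatever happens at the prime $2$.
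\end{remarks}

We now return to MacMahon's series. Let $\mathcal A$ be the set of numbers $z+z^{-1}$, where $z$ is a root of unity of $2$-power order. It contains $0$ and $\pm2$.

\begin{theorem}\label{thm:cubic}
The series $\V_t(a;q)$ with $t\ge0$ and $a\in\mathcal A$ satisfy no nonzero homogeneous polynomial relation of degree three over $\C$.
\end{theorem}

\begin{example}
Take $a=-2$. By counting dimensions, the products $\U_{t_1}\U_{t_2}\U_{t_3}$ with $t_1\ge t_2\ge t_3\ge0$ and $t_1+t_2+t_3\le w$ form a basis of the level one quasimodular forms of weight at most $2w$ (compare the work of Bachmann and Yu \cite{BY} on Schur MacMahon series). The degree three is optimal. Indeed, there are $12$ products of four factors with $t_1+\cdots+t_4\le4$, and they lie in a space of dimension $11$.
\end{example}

Section~\ref{sec:prelim} collects what we need about half-integral weight, Eisenstein congruences, and traces in characteristic two. Section~\ref{sec:traces} contains the algebraic core of the argument. We deduce Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sec:nonvanishing}, and Theorem~\ref{thm:cubic} in Section~\ref{sec:cubic}.

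\section{Preliminaries}\label{sec:prelim}

\subsection{Forms of half-integral weight}
Put $q=e^{2\pi i\tau}$ and $\theta(\tau)=\sum_{n\in\Z}q^{n^2}$. For $F=\sum b(n)q^n\in S_{k+1/2}(\Gamma_0(L),\chi)$ and a prime $\ell\nmid L$, the $n$th coefficient of $T(\ell^2)F$ is \cite{Sh}
\begin{equation}\label{eq:hecke}
b(\ell^2n)+\chi(\ell)\left(\frac{(-1)^kn}{\ell}\right)\ell^{k-1}b(n)+\chi(\ell)^2\ell^{2k-1}b(n/\ell^2).
\end{equation}
This space has a basis of forms with coefficients in the ring of integers of a number field \cite{SS}. Moreover, the action of the finite adelic metaplectic group preserves algebraicity of Fourier coefficients.

Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$, and write $\mathbf n(x)=\pmat{1&x\\0&1}$. The local theta correspondence for $\psi_v$ attaches to the local component of $f$ at $v$ an irreducible genuine representation $\sigma_v$ of $\Mp_2(\Q_v)$. We use the following results of Waldspurger \cite{W1,W3}; see \cite{Gan} for an exposition.

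\begin{theorem}[Waldspurger]\label{thm:W}
Let $f$ be a newform of weight $2k$ on $\Gamma_0(N)$.
\begin{enumerate}
\item Every $\sigma_v$ has a nonzero $\psi_v$-Whittaker functional. The representation $\sigma_\infty$ is the holomorphic discrete series of weight $k+1/2$. For $\ell\nmid2N$, the representation $\sigma_\ell$ is unramified, and the associated eigenvalue of $T(\ell^2)$ is $\lambda_f(\ell)$ times a root of unity.
\item Suppose that an odd prime $p$ divides $N$ exactly once. Then either $\sigma_p$ is the odd Weil representation for $\psi_p$, or it is one of the two constituents of an unramified principal series. In the second case, the other constituent is the even Weil representation for $x\mapsto\psi_p(ux)$, with $u$ a nonsquare unit.
\item If $\varepsilon(f)=+1$, then $\sigma=\otimes_v\sigma_v$ is cuspidal automorphic. The $\psi$-th Fourier coefficient vanishes identically on $\sigma$ if and only if $L(f,k)=0$.
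\end{enumerate}
\end{theorem}

\subsection{Primes dividing the level exactly once}
This subsection is needed only for types (B) and (C). For an odd prime $p$, put
\[
K'_p:=\left\{\pmat{\alpha&\beta\\\gamma&\delta}\in\SL_2(\Q_p):\ \alpha,\delta\in\Z_p,\ \beta\in p^{-1}\Z_p,\ \gamma\in p\Z_p\right\}.
\]
This group is isomorphic to $\SL_2(\Z_p)$, and the metaplectic cover splits uniquely over it. The Weil representations of $\SL_2(\F_p)$ have four irreducible constituents, of dimensions $(p\pm1)/2$. We say that a vector is of \emph{Weil type at $p$} if it generates under $K_p'$ a sum of copies of these four representations.

\begin{lemma}\label{lem:type}
Let $p$ be an odd prime.
\begin{enumerate}
\item If $p$ divides $N$ exactly once, then $\sigma_p$ contains a nonzero vector of Weil type on which $\mathbf n(x)$ acts by $\psi_p(x)$ for all $x\in p^{-1}\Z_p$.
\item Suppose that the automorphic representation of a cuspidal eigenform of integral weight at least two contains a nonzero vector of Weil type at $p$. Then its $2$-adic Galois representation has trace zero on the elements of inertia at $p$ that move $\sqrt p$.
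\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the odd Weil representation, the odd functions on $\Z_p/p\Z_p$ in the Schr\"odinger model form a finite odd Weil representation of $K'_p$. We take the function $\mathbf 1_{1+p\Z_p}-\mathbf 1_{-1+p\Z_p}$.

In the other case, consider the vectors in the principal series that are fixed by the kernel of $K'_p\to\SL_2(\F_p)$. They form the representation of $\SL_2(\F_p)$ induced from the quadratic character of the Borel subgroup. This is the sum of the two constituents of dimension $(p+1)/2$, and it contains an eigenvector of the required kind. The even Weil representation for $\psi_p(ux)$ has no such eigenvector, because $uy^2\not\equiv1\pmod p$. Hence the eigenvector occurs in $\sigma_p$.

(2) After a twist, the local component at $p$ has depth zero. The associated representation of $\GL_2(\F_p)$ contains a constituent of a Weil representation upon restriction to $\SL_2(\F_p)$. It is therefore an irreducible principal series or cuspidal representation that is isomorphic to its quadratic twist. So the inertial parameter has the form $\eta\oplus\eta\kappa$, where $\kappa$ is the quadratic character of inertia. This form is preserved by twisting, and the claim follows from local-global compatibility \cite{Ca}.
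\end{proof}

\subsection{Eisenstein congruences}
Results like the next one go back to Ono and Taguchi \cite{OT}. We include a short proof by the method of Ash and Stevens \cite{AS}.

\begin{lemma}\label{lem:even}
If $M\in\{1,3,5,7,9,15\}$, then every newform on $\Gamma_0(2^nM)$ is $2$-Eisenstein.
\end{lemma}

\begin{proof}
The group $\Gamma=\Gamma_0(M)\cap\Gamma(2)$ is conjugate to $\Gamma_0(4M)$, and $\overline\Gamma=\Gamma/\{\pm1\}$ is free. By Eichler--Shimura and Shapiro's lemma, the reductions of the $\lambda_f(\ell)$ occur as Hecke eigenvalues in $H^1(\overline\Gamma,W)$, for a finite-dimensional smooth representation $W$ of $\GL_2(\Z_2)$ over $\overline\F_2$. Both $\Gamma$ and the matrices $\pmat{1&0\\0&\ell}$ with $\ell$ odd lie in the pro-$2$ group $1+2M_2(\Z_2)$. Under this group, $W$ has a filtration with trivial quotients. So the eigenvalues occur in $H^1(\overline\Gamma,\overline\F_2)=H^1(\overline\Gamma,\Z)\otimes\overline\F_2$. By the Deligne--Serre lifting lemma, they are the reductions of eigenvalues on $M_2(\Gamma_0(4M))$.

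Now $4M$ divides $28$, $36$, or $60$. The Eisenstein series of these levels have eigenvalues $\pm(1+\ell)$. The newforms that occur belong to the isogeny classes of elliptic curves of conductors $14$, $15$, $20$, $30$, and $36$. These curves have a rational point of order two, so all the eigenvalues are even.
\end{proof}

\subsection{Traces in characteristic two}
Let $A$ be a commutative $\F_2$-algebra. By a \emph{square-zero trace} on a group $G$, we mean a map $\tr:G\to A$ such that
\begin{equation}\label{eq:axioms}
\tr(1)=0,\qquad \tr(gh)=\tr(hg),\qquad \tr(gh)+\tr(gh^{-1})=\tr(g)\tr(h),\qquad \tr(g)^2=0.
\end{equation}
We extend $\tr$ linearly to $A[G]$, and let $R$ be the quotient of $A[G]$ by the two-sided ideal of all $r$ with $\tr(rg)=0$ for every $g\in G$. Then $\tr$ is defined on $R$, and $g+g^{-1}=\tr(g)$ in $R$. Applying this to $g$, $h$, and $gh$, we obtain the identities
\begin{equation}\label{eq:CH}
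g^2=1+\tr(g)g,\qquad hg=gh+\tr(g)h+\tr(h)g+\tr(gh)+\tr(g)\tr(h)
\end{equation}
in $R$. In particular, $g^4=1$ in $R$.

For $h_1,\dots,h_d\in G$ and $I\subset\{1,\dots,d\}$, let $h_I$ be the product of the $h_i$ with $i\in I$, taken in increasing order. The following is a form of the classical trace calculus of Vogt and Fricke.

\begin{lemma}\label{lem:normal}
Let $w$ be a word in $h_1,\dots,h_d$, and let $I$ be the set of indices that occur in $w$ an odd number of times. Then $\tr(w)+\tr(h_I)$ is a sum of products $\tr(h_{J_1})\cdots\tr(h_{J_r})$ with $r\ge2$, where the $J_i$ are nonempty and have symmetric difference $I$. This expression depends only on the word $w$, and not on $G$ or $\tr$.
\end{lemma}

\begin{proof}
Use \eqref{eq:CH} to sort the letters and to remove squares. Each step preserves the parity of the number of occurrences of each letter, where occurrences inside traces are counted. We obtain $h_I$ plus a sum of terms $h_J$, each multiplied by a nonempty product of traces. Now apply $\tr$ and use $\tr(1)=0$.
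\end{proof}

\section{Vanishing of Products of Traces}\label{sec:traces}
Fix primes as in Theorem~\ref{thm:general}. Put $P=p$ in types (A) and (B), and $P=pp'$ in type (C). Let $G_{2P}$ be the Galois group of the maximal extension of $\Q$ unramified outside $2P$ and $\infty$. Its maximal elementary abelian $2$-quotient is
\[
E:=\Gal\bigl(\Q(\zeta_8,\sqrt r:\ r\mid P)/\Q\bigr),\qquad \zeta_m:=e^{2\pi i/m}.
\]
We write $E$ additively, and denote the image of $g$ in $E$ by $[g]$.

\begin{theorem}\label{thm:traces}
Let $\tr$ be a locally constant square-zero trace on $G_{2P}$. In types {\rm(B)} and {\rm(C)}, assume for each prime $r\mid P$ that $\tr$ vanishes on the elements of inertia at $r$ that move $\sqrt r$. If $m\ge1$ and $[g_1]+\cdots+[g_m]=0$, then
\[
\tr(g_1)\cdots\tr(g_m)=0.
\]
\end{theorem}

We first make some reductions that apply to all three types. Let $G$ be the image of $G_{2P}$ in $R^\times\times E\times\Gal(\Q(\zeta_{16})/\Q)$. It is finite of exponent four, so it is a $2$-group, and its Frattini quotient is $E$. Thus any lift of a basis of $E$ generates $G$. We regard $\tr$ as a function on $G$.

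We give a product $\tr(g_1)\cdots\tr(g_m)$ with $m\ge1$ the \emph{degree} $\sum[g_i]$, and let $A_e$ be the additive span of the products of degree $e$. We must prove that $A_0=0$. If $[h_1],\dots,[h_d]$ is a basis of $E$, then Lemma~\ref{lem:normal} shows that $A_e$ is spanned by the nonempty squarefree monomials of degree $e$ in the $\tr(h_I)$.

Let $c\in G$ be a complex conjugation, so that $\tr(c)=c+c^{-1}=0$ when $c$ is viewed in the representations of Section~\ref{sec:nonvanishing}. Since this vanishing is used throughout, we include $\tr(c)=0$ in what we mean by a square-zero trace on $G_{2P}$. Let $s$ generate the image of inertia at $p$, and let $\phi$ be a Frobenius element at $p$. The ramification at $p$ is tame, so
\begin{equation}\label{eq:tame}
\phi s\phi^{-1}=s^p.
\end{equation}
We are free to replace $\phi$ by $s\phi$. In types (B) and (C), we have $\tr(s)=0$. Then $s^2=1$ in $R$, so $s$ and $\phi$ commute in $R$, and \eqref{eq:CH} gives
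\begin{equation}\label{eq:absorb}
\tr(\phi)\,s=\tr(s\phi),\qquad \tr(s\phi)\,s=\tr(\phi)\qquad\text{in }R.
\end{equation}

\subsection{The Case of Type (A)}
Here $[c],[s],[\phi]$ is a basis of $E$. Put
\[
(x_1,x_2,x_3):=(\tr(s),\tr(\phi),\tr(s\phi)),\qquad (y_1,y_2,y_3):=(\tr(cs),\tr(c\phi),\tr(cs\phi)).
\]
Then $A_0$ is spanned by the seven monomials
\begin{equation}\label{eq:seven}
x_1x_2x_3,\quad x_1y_2y_3,\quad y_1x_2y_3,\quad y_1y_2x_3,\quad x_iy_ix_jy_j\ \ (i<j).
\end{equation}
We claim that
\begin{equation}\label{eq:fricke}
x_1x_2x_3+x_1y_2y_3+y_1x_2y_3+y_1y_2x_3=0.
\end{equation}
By \eqref{eq:CH}, we have $\tr(c\phi s)=y_3+x_1y_2+x_2y_1$. Hence \eqref{eq:axioms} yields
\[
x_1y_2y_3+y_1x_2y_3=\tr(cs\phi)\tr(c\phi s)=\tr(cs\phi c\phi s)+\tr(s\phi s^{-1}\phi^{-1}).
\]
Since $\phi c\phi=y_2\phi+c$ and $scs=y_1s+c$ in $R$, the first term on the right is $y_1y_2x_3$. The second is
\begin{equation}\label{eq:comm}
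\tr(s\phi s^{-1}\phi^{-1})=x_3^2+\tr(s^2\phi^2)=x_1x_2x_3.
\end{equation}
This proves \eqref{eq:fricke}.

Suppose that $p\equiv3\pmod8$. Then \eqref{eq:tame} reads $\phi s=s^{-1}\phi=s\phi+x_1\phi$. Comparing with \eqref{eq:CH}, we get $x_2s+x_3+x_1x_2=0$ in $R$. Taking the trace gives $x_1x_2=0$, and so $x_2s=x_3$. We multiply this by $c$, $sc$, and $\phi c$ and take traces, which gives
\[
x_2y_1=0,\qquad x_3y_1=0,\qquad x_2y_3=x_3y_2.
\]
In particular, $x_2y_2x_3y_3=(x_2y_3)^2=0$. So every monomial in \eqref{eq:seven} other than $x_1y_2y_3$ vanishes, and that one vanishes by \eqref{eq:fricke}.

Suppose that $p\equiv5\pmod8$. Then $s$, $\phi$, and $s\phi$ commute. We apply \eqref{eq:CH} to two of them, multiply by $c$, and take the trace. This gives $x_iy_j=x_jy_i$ for all $i,j$. So the quartic monomials in \eqref{eq:seven} are squares and vanish, and the last three terms of \eqref{eq:fricke} are equal. The first term vanishes by \eqref{eq:comm}. Hence all four terms vanish.

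\subsection{The Case of Type (B)}
Choose $\gamma\in G$ with $\gamma(\zeta_{16})=\zeta_{16}^3$, and choose $\phi$ so that $[\phi]=[c]$. Then $[c],[s],[\gamma]$ is a basis of $E$. Put
\[
x:=\tr(\gamma),\quad x':=\tr(s\gamma),\quad y:=\tr(c\gamma),\quad y':=\tr(cs\gamma),\quad z:=\tr(cs).
\]
Since $\tr(c)=\tr(s)=0$, the group $A_0$ is spanned by $zxy'$, $zx'y$, and $Q:=xyx'y'$.

Write $\phi$ as a word $w$ in $c,s,\gamma$. Then $c$ occurs an odd number of times and $\gamma$ occurs $2m$ times for some $m$. The action on $\zeta_{16}$ gives $-9^m\equiv7\pmod{16}$, so $m$ is odd. By Lemma~\ref{lem:normal},
\begin{align}
\tr(\phi)&=\alpha xy+\beta x'y'+\mu zxx'+\nu zyy',\label{eq:phi}\\
\tr(s\phi)&=z+\alpha'xy'+\beta'x'y+\mu'zQ,\label{eq:sphi}
\end{align}
with coefficients in $\F_2$ that depend only on $w$.

We claim that $\alpha+\beta=1$. To see this, evaluate $w$ at the matrices
\[
c=\pmat{1&Y\\0&1},\qquad s=\pmat{1&0\\0&1},\qquad \gamma=\pmat{X&1\\1&0}
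\]
over $\F_2[X,Y]/(X^2,Y^2)$. The matrix trace satisfies \eqref{eq:axioms} on the group they generate, and it vanishes at $c$ and $s$. By \eqref{eq:phi}, the trace of $w$ is $(\alpha+\beta)XY$.

We now compute this trace in a second way. By Lemma~\ref{lem:normal}, a word that is odd in both $c$ and $\gamma$ has trace $X+Y$. Since $\gamma+\gamma^{-1}=X$, inverting one letter $\gamma^{\pm1}$ of $w$ changes the trace by $X(X+Y)=XY$. It also changes the exponent sum of $\gamma$ by $\pm2$. By such inversions and by cancellations, we can shorten the cyclic word $w$ until it alternates between $c$ and $\gamma^{\pm1}$ or has a single letter. Parity leaves only the word $c$, which has trace zero. So the trace of $w$ is $mXY=XY$, which proves the claim.

We return to $G$. Multiplying the first identity in \eqref{eq:absorb} by $\gamma$, $s\gamma$, and $\gamma c$ and taking traces, we get
\[
\tr(\phi)x'=\tr(s\phi)x,\qquad \tr(\phi)x=\tr(s\phi)x',\qquad \tr(\phi)y'=\tr(s\phi)y.
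\]
Together with \eqref{eq:phi}, these give
\[
\beta Q=\tr(\phi)xy=\tr(s\phi)x'y=\tr(\phi)x'y'=\alpha Q.
\]
Hence $Q=0$, and every term in this chain is zero. By \eqref{eq:sphi}, we conclude that $zx'y=\tr(s\phi)x'y=0$ and $zxy'=\tr(s\phi)xy'=\tr(\phi)x'y'=0$.

\subsection{The Case of Type (C)}
Let $s',\phi'$ be the analogues of $s,\phi$ at $p'$. The element $c\phi\phi'$ fixes $\zeta_8$, so we can choose the Frobenius elements such that $[c\phi\phi']=0$. Put $\mathcal D=\{s,\phi,s\phi\}$ and $\mathcal D'=\{s',\phi',s'\phi'\}$. We first show that
\begin{equation}\label{eq:local}
\tr(d)A_{[d]}=0\qquad\text{for all }d\in\mathcal D\cup\mathcal D'.
\end{equation}
The argument is symmetric in $p$ and $p'$, and $\tr(s)=0$. So we may assume that $d=\phi$ or $d=s\phi$.

We use the generators $c,s',\phi',s$, and put
\[
x:=\tr(\phi'),\quad x':=\tr(s'\phi'),\quad y:=\tr(c\phi'),\quad y':=\tr(cs'\phi'),\quad z:=\tr(cs').
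\]
The squarefree monomials of degree $[\phi]=[c\phi']$ in these elements are $y$, $x'z$, $xx'y'$, and $xyy'z$. By \eqref{eq:absorb} at $p'$, we have $xz=x'z=0$ and $xy'=x'y$. So the last three monomials vanish.

In the presence of a factor $\tr(\phi)$ or $\tr(s\phi)$, the identities \eqref{eq:absorb} allow us to delete a letter $s$ from any word, at the cost of interchanging these two factors. After deleting all letters $s$ and applying Lemma~\ref{lem:normal}, we find that $\tr(d)A_{[d]}\subset\F_2\cdot\tr(\phi)y$. The same procedure, applied to a word representing $\phi$, gives $\tr(\phi)^2=\tr(\phi)y$. Since $\tr(\phi)^2=0$, this proves \eqref{eq:local}.

Next we use the generators $s,\phi,s',\phi'$. By \eqref{eq:local}, the group $A_0$ is spanned by the products
\begin{equation}\label{eq:mixed}
\tr(d_1d_1')\cdots\tr(d_md_m'),\qquad d_i\in\mathcal D,\ d_i'\in\mathcal D',
\end{equation}
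of degree zero. We have $\tr(d_1d_2d_1'd_2')=\tr(d_2d_1'd_2'd_1)$. On the right, we move $d_1$ past $d_2'$ and $d_1'$ by \eqref{eq:CH}. Since $d_1$ and $d_2$ commute in $R$, we obtain
\[
\tr(d_1d_1')\tr(d_2d_2')=\tr(d_1d_2')\tr(d_2d_1')+\cdots.
\]
The omitted products have the same degree and contain a factor $\tr(d_i)$ or $\tr(d_i')$. By \eqref{eq:local}, a product \eqref{eq:mixed} of degree zero is therefore unchanged when the $d_i'$ are permuted.

In such a product, each of the six elements of $\mathcal D\cup\mathcal D'$ occurs with multiplicity congruent to $m$ modulo $2$. If $m$ is even, we can rearrange the product to contain a square, so it vanishes. If $m$ is odd, we can rearrange it to contain $\tr(\phi\phi')$. Lemma~\ref{lem:normal}, applied to a word representing $c$, writes $\tr(\phi\phi')=\tr(\phi\phi')+\tr(c)$ as a sum of products of at least two traces of the same total degree. So our product is a sum of longer products \eqref{eq:mixed} of degree zero. Those with more than nine factors contain a square, and descending induction on $m$ shows that all of them vanish. This completes the proof of Theorem~\ref{thm:traces}.\qed

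\section{Nonvanishing of Central Values}\label{sec:nonvanishing}

\subsection{Proof of Theorem~\ref{thm:general}}
Let $f$ be $2$-Eisenstein at $\p$ with $\varepsilon(f)=+1$, and suppose that $L(f,k)=0$. Let $P$ be as in Section~\ref{sec:traces}, where we take $p=3$ if $M=1$.

We first choose a suitable vector in $\sigma$. For each prime $v\mid2P$, take a vector in $\sigma_v$ on which the Whittaker functional is nonzero, and average its translates by $\mathbf n(x)$ over $x\in(8P)^{-1}\Z_v$ against $\psi_v^{-1}$. This does not change the value of the functional. We obtain a nonzero vector on which these $\mathbf n(x)$ act by $\psi_v(x)$. In types (B) and (C), we use instead the vector of Lemma~\ref{lem:type}(1) at the primes dividing $P$. We take the spherical vector at all other primes, and the lowest weight vector at infinity.

By Theorem~\ref{thm:W}, this gives a nonzero cusp form of weight $k+1/2$ on $\Gamma_1(L)$, where $L$ is a power of $2P$. It is supported on exponents $n\equiv1\pmod{8P}$. The diamond operators come from diagonal elements at the primes dividing $2P$. They preserve $\sigma$ and the Weil type conditions, and they multiply the class of the exponents modulo $8P$ by the square of a unit. Projecting to a suitable character $\chi$, we obtain a nonzero form
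\[
F=\sum_{n\ge1}b(n)q^n\in S_{k+1/2}(\Gamma_0(L),\chi)
\]
with the following properties:
\begin{enumerate}
\item[(i)] $b(n)=0$ unless $n$ is the square of a unit modulo $8P$;
\item[(ii)] for $\ell\nmid2P$, it is an eigenform of $T(\ell^2)$ with eigenvalue $\lambda_f(\ell)$ times a root of unity;
\item[(iii)] in types (B) and (C), it is of Weil type at the primes dividing $P$;
\item[(iv)] $b(1)=0$.
\end{enumerate}
The last property follows from Theorem~\ref{thm:W}(3), because $L(f,k)=0$. These are linear conditions defined over $\overline\Q$. So we may assume that the $b(n)$ lie in the ring of integers $\mathcal O$ of the completion at $\p$ of a number field containing the values of $\chi$, and that they are not all divisible by $\p$. Let $\F$ be the residue field, and let $\overline F\in\F[[q]]$ be the reduction of $F$. Then $\overline F\ne0$.

We now pass to integral weight. The cusp form $F^*(\tau):=F(\tau)\theta(P\tau)$ has weight $k+1$, and its character is $\chi$ times a character of order at most two. Its reduction is $\overline F$. Since $\theta(P\tau)$ is fixed by $K'_r$ for the primes $r\mid P$, the form $F^*$ also has property (iii).

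Modulo $\p$, the integral weight operator $T_\ell$ replaces $b(n)$ by $b(\ell n)+\chi(\ell)b(n/\ell)$. Hence $T_\ell^2$ replaces $b(n)$ by
\[
b(\ell^2n)+\chi(\ell)\mathbf 1_{\ell\nmid n}\,b(n)+\chi(\ell)^2b(n/\ell^2),
\]
which is the reduction of \eqref{eq:hecke}. Since $f$ is $2$-Eisenstein, property (ii) gives
\begin{equation}\label{eq:square}
T_\ell^2\,\overline F=0\qquad\text{for all primes }\ell\nmid2P.
\end{equation}

Let $\mathbb T$ be the $\mathcal O$-algebra generated by these $T_\ell$ acting on the Hecke module generated by $F^*$. It is reduced and finite over $\mathcal O$. By the Chebotarev density theorem, the Galois representations of the eigencomponents of $F^*$ give a continuous trace function $G_{2P}\to\mathbb T$ that sends $\mathrm{Frob}_\ell$ to $T_\ell$. It vanishes at complex conjugation, because these representations are odd. Their common determinant takes values in $\mathcal O^\times$.

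Let $A$ be the image of $\mathbb T$ in the endomorphisms of $\mathbb T\overline F$. We push the trace function to $A$, and divide it by the unique square root in $\F^\times$ of the determinant. The resulting function $\tr:G_{2P}\to A$ is locally constant and satisfies the first three identities in \eqref{eq:axioms}. Moreover, $\tr(\mathrm{Frob}_\ell)\in\F^\times T_\ell$. So the last identity follows from \eqref{eq:square} and the Chebotarev density theorem. In types (B) and (C), the hypothesis on inertia holds by Lemma~\ref{lem:type}(2). Thus Theorem~\ref{thm:traces} applies to $\tr$.

Finally, let $n$ be the square of a unit modulo $8P$, and let $n_0$ be its squarefree part. In $A$ we have $T_\ell^2=0$ and $T_{\ell^{j+1}}=T_\ell T_{\ell^j}+\chi(\ell)T_{\ell^{j-1}}$. So $T_n$ is a scalar multiple of $\prod_{\ell\mid n_0}T_\ell$. Since $n_0$ is also a square modulo $8P$, we have $\sum_{\ell\mid n_0}[\mathrm{Frob}_\ell]=0$. By Theorem~\ref{thm:traces}, we get $T_n=0$ if $n_0>1$. If $n_0=1$, then $T_n$ is a scalar. The reduction of $b(n)$ is the coefficient of $q$ in $T_n\overline F$, so in both cases it is a multiple of the reduction of $b(1)$. By (i) and (iv), we conclude that $\overline F=0$. This contradiction proves the theorem.\qed

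\subsection{Proof of Theorem~\ref{thm:main}}
The values $M=1,3,5,9$ are of type (A), the value $M=7$ is of type (B), and $M=15$ is of type (C). If $\varepsilon(f)=+1$, then Lemma~\ref{lem:even} and Theorem~\ref{thm:general} give $L(f,k)\ne0$. The converse follows from the functional equation.\qed

\section{Proof of Theorem~\ref{thm:cubic}}\label{sec:cubic}
For $a=z+z^{-1}$, the Jacobi triple product identity gives
\[
J(a;q)=\sum_{m\ge0}C_m(a)q^{m(m+1)/2},\qquad C_m(a):=\frac{z^{m+1}+z^{-m}}{1+z}.
\]
Here $C_m=C_{-1-m}$ is a monic polynomial of degree $m$ for $m\ge0$. Expanding the product $J(a+X;q)$ in $X$ shows that $\V_t=\frac1{t!}\partial_a^tJ$. Hence
\[
\V_t(a;q)=\sum_{n>0\text{ odd}}h_{t,a}(n)q^{(n^2-1)/8},\qquad h_{t,a}(2m+1):=\frac{C_m^{(t)}(a)}{t!}.
\]
The functions $h_{t,a}$ are even. They are linearly independent, since the $C_m$ span $\C[a]$. For $a\in\mathcal A$, each is polynomial on the residue classes modulo some power of $2$.

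A nonzero cubic relation therefore gives a nonzero function $\Phi$ on $\R^3\times(\Z_2^\times)^3$, polynomial in the first variable and locally constant in the second. It is invariant under simultaneous signed permutations of the coordinates, and
\begin{equation}\label{eq:shell}
\sum_{v\in\Z^3,\ v\cdot v=n}\Phi(v,v)=0\qquad\text{for all }n\equiv3\pmod 8.
\end{equation}
Write $\Phi=\sum\Phi_{j,\eta}$, where $\Phi_{j,\eta}$ is homogeneous of degree $j$ in the first variable, and transforms by the finite order character $\eta$ under scaling of the second by $\Z_2^\times$. Each $\Phi_{j,\eta}$ is determined by its values on pairs of vectors with $v\cdot v=3$.

Let $\mathbf G=\mathrm{SO}(3)$, which is the group of projective units of Hamilton's quaternions over $\Q$, and let $K=\prod_{\ell\text{ odd}}\mathbf G(\Z_\ell)$. The stabilizer $\mathbf T$ of $v_0=(1,1,1)$ is the torus attached to $\Q(\sqrt{-3})$. We have $\mathbf G(\A)=\mathbf G(\Q)\mathbf G(\R)\mathbf G(\Q_2)K$, and $\mathbf G(\Z[1/2])$ is the rotation group of the cube. So
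\[
(g_\infty,g_2)\longmapsto\Phi_{j,\eta}(g_\infty v_0,g_2v_0)
\]
extends to a right $K$-invariant automorphic form on $\mathbf G$. We decompose it as a finite sum $\sum_\pi\varphi_{j,\eta,\pi}$ over automorphic representations $\pi$. It suffices to show that every $\varphi_{j,\eta,\pi}$ is zero.

Let $\lambda_\pi(\ell)$ be the eigenvalue on $\pi$ of the sum over the $\ell+1$ neighbors at $\ell$, and let $\chi_{-3}=\left(\frac{-3}{\cdot}\right)$. The eight integral vectors with $v\cdot v=3$ form a single orbit under the rotations of the cube. For squarefree $m$ prime to $6$, Eichler's relation between ternary representations and Hecke operators turns \eqref{eq:shell} with $n=3m^2$ into
\begin{equation}\label{eq:mult}
\sum_{j,\eta,\pi}\varphi_{j,\eta,\pi}(1)\prod_{\ell\mid m}\ell^j\eta(\ell)\bigl(\lambda_\pi(\ell)-\chi_{-3}(\ell)\bigr)=0.
\end{equation}
The factor at $\ell$ is the Frobenius trace of a virtual $2$-adic Galois representation. This is a two-dimensional representation unramified at $3$, minus a character ramified at $3$. The character determines $(j,\eta)$, and the two-dimensional part then determines $\pi$. So any two of the multiplicative functions in \eqref{eq:mult} differ at infinitely many primes, and hence these functions are linearly independent. It follows that $\varphi_{j,\eta,\pi}(1)=0$ for all $j,\eta,\pi$.

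Suppose that some $\varphi=\varphi_{j,\eta,\pi}$ is nonzero. Then $\pi$ is not one-dimensional, since $\varphi(1)=0$. By the Jacquet--Langlands correspondence, it belongs to a newform $f$ of some weight $2k$, trivial character, and $2$-power level. The vector $\varphi$ is fixed by $\mathbf T(\R)\mathbf T(\Q_2)K$, so it is a pure tensor by local multiplicity one. Since $\Q(\sqrt{-3})$ has class number one, its period over $\mathbf T(\Q)\backslash\mathbf T(\A)$ is a multiple of $\varphi(1)=0$.

Waldspurger's formula \cite{W2} expresses the squared absolute value of this period as a nonzero constant times $L(f,k)L(f\otimes\chi_{-3},k)$ times a product of local toric integrals. These integrals are nonzero at $2$ and $\infty$, where the torus is compact and fixes the vector. They are nonzero at odd primes, where the spherical vector is a test vector by Gross and Prasad \cite{GP}. Hence
\begin{equation}\label{eq:product}
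L(f,k)\,L(f\otimes\chi_{-3},k)=0.
\end{equation}

It remains to compute the root numbers. All local components of $\pi$ carry a $\mathbf T$-invariant functional, so the theorem of Tunnell and Saito \cite{Tu,Sa} gives $\varepsilon(f)\varepsilon(f\otimes\chi_{-3})=1$. Let $w$ be a rational rotation with $wv_0=-v_0$. For $v\in\{2,\infty\}$, it acts on the $\mathbf T(\Q_v)$-fixed line of $\pi_v$ by minus the local root number of $f$. At $2$ this is \cite[Theorem~4]{Pr}, and at $\infty$ it is the parity of the Legendre polynomial of degree $k-1$. Since $\Phi_{j,\eta}$ is even, the element $w_\infty w_2$ fixes $\varphi$. Thus $\varepsilon(f)=+1$, and hence also $\varepsilon(f\otimes\chi_{-3})=+1$.

The levels of $f$ and $f\otimes\chi_{-3}$ have odd parts $1$ and $9$. By Theorem~\ref{thm:main}, both central values are nonzero, which contradicts \eqref{eq:product}.\qed

\end{document}
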